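\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ax}{\mathbb{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Bernstein problem in asymptotically flat spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire solutions of the minimal surface equation on asymptotically flat manifolds, with no growth assumption. In dimensions four to seven they correspond to the affine functions. In dimension three, a positive ADM mass $m$ creates a further solution in every direction. It grows exponentially, at the exact rate $1/(2m)$, and it is unique under a mild decay condition on the scalar curvature. As a result, $\R^3$ is the only asymptotically flat 3-manifold of non-negative scalar curvature over which all entire minimal graphs have polynomial growth.
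\end{abstract}

\maketitle

\section{Introduction}

The mass of an asymptotically flat manifold disappears when the metric is blown down, and yet it governs the global behaviour of minimal surfaces. Carlotto \cite{Car16} asked whether such a manifold can contain a complete stable minimal hypersurface, and presented this question as an extension of the Bernstein problem. He proved that a non-flat, asymptotically Schwarzschildean 3-manifold of non-negative scalar curvature contains no non-compact, properly embedded one. He deduced that Plateau solutions with diverging planar boundaries drift off to infinity. For general asymptotics stable planes may exist \cite{CS16}, but area-minimizing ones do not, by a theorem of Chodosh and Eichmair \cite[Theorem 1.6]{CCE16}. We refer to \cite{EK23} for higher dimensions.

These results show that the mass destroys the area-minimizing planes of $\R^3$. Here we solve the Bernstein problem itself in these spaces, and find the objects that take the place of those planes.

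\begin{problem}
Given an asymptotically flat manifold $(M^n,g)$, determine all functions $u:M\to\R$ whose graph is minimal in $M\times\R$, that is to say all entire solutions of
\begin{equation}\label{mse}
\dv_g\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0.
\end{equation}
\end{problem}

On $\R^n$ with $n<8$ all solutions are affine, by the work of Bernstein, De Giorgi, Almgren and Simons (see \cite{Giu84}). For $n\geq 8$ there are others \cite{BdGG69}. Even those are conjectured to have polynomial growth; this question goes back to Bombieri and Giusti \cite{BG72}, and Simon \cite{Sim89} answered it under a hypothesis on the tangent cone. On curved spaces, Liouville and splitting theorems are known for positive solutions and for solutions of at most linear growth when the Ricci curvature is non-negative \cite{RSS13, DJX16, CGMR21}. An asymptotically flat manifold satisfies that condition only if it is flat.

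The product $M\times\R$ blows down to $\R^{n+1}$, so one would expect all solutions to be asymptotically affine when $n<8$. We show that this fails in the physical dimension as soon as the mass is positive. In the statements below, $x$ denotes the coordinates at infinity and $Du$ the coordinate gradient. We say that an entire solution is
\begin{enumerate}
\item[(L)] of \textsl{linear type}, with slope $p\in\R^n$, if $Du\to p$ as $x\to\infty$;
\item[(V)] of \textsl{vertical type}, with direction $e\in S^{n-1}$, if $|Du|\to\infty$ and $Du/|Du|\to e$ as $x\to\infty$.
\end{enumerate}
Our manifolds are connected and complete, with one end and no boundary. Uniqueness is always meant up to an additive constant. No sign is imposed on the scalar curvature $R$ unless we say so.

\begin{theorem}\label{thm:1}
Let $(M,g)$ be an asymptotically flat 3-manifold of ADM mass $m$. Every entire solution of \eqref{mse} is of linear or of vertical type, and there is exactly one solution of each slope $p\in\R^3$. If $m<0$ there are no solutions of vertical type. If $m>0$, then:
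\begin{enumerate}
\item for every $e\in S^2$ there is a solution of vertical type with direction $e$;
\item every such solution satisfies
\begin{equation}\label{rate}
2m\,\arsinh u(x)=e\cdot x+o(|x|)\qquad\textrm{as } x\to\infty;
\end{equation}
\item if $R=O(|x|^{-q})$ for some $q>3$, the solution with direction $e$ is unique, and the space of all entire solutions modulo constants is homeomorphic to a closed 3-ball.
\end{enumerate}
\end{theorem}

The hypothesis in (3) holds for all scalar flat and all asymptotically Schwarzschildean metrics. The homeomorphism sends $u$ to the limit of the upward normal of its graph, which is a point of the closed upper hemisphere of $S^3$. For the flat metric, the equator of this hemisphere corresponds to the vertical hyperplanes $\Pi\times\R$, which are not graphs. Any amount of positive mass bends each of them into an entire graph.

This phenomenon is peculiar to dimension three.

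\begin{theorem}\label{thm:2}
Let $(M,g)$ be an asymptotically flat manifold of dimension $4\leq n<8$. Every entire solution of \eqref{mse} is of linear type, and there is exactly one solution of each slope $p\in\R^n$.
\end{theorem}

Together with the Positive Mass Theorem, Theorem \ref{thm:1} gives a rigidity statement and a formula for the mass.

\begin{corollary}\label{cor:3}
Let $(M,g)$ be an asymptotically flat 3-manifold of non-negative scalar curvature. If all entire minimal graphs over $M$ have polynomial, or merely subexponential, growth, then $(M,g)$ is isometric to $\R^3$. If $(M,g)$ is not isometric to $\R^3$, then
\[
\frac{1}{2m}=\max_u\ \limsup_{x\to\infty}\frac{\log(1+|u(x)|)}{|x|},
\]
where $u$ ranges over the entire solutions of \eqref{mse}.
\end{corollary}

In particular, polynomial growth fails for scalar flat metrics on $\R^3$ that are arbitrarily close to the Euclidean one. For the metrics of \cite{CS16}, the rate $1/(2m)$ is observed even along directions in which the space is exactly flat. We do not address the Euclidean conjecture for $n\geq8$. We also leave open whether solutions of vertical type can exist when $m=0$ and $R$ is negative somewhere.

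Here is a heuristic explanation of \eqref{rate}, in the Schwarzschild metric. Write a nearly vertical hypersurface as $x^3=f(y,t)$, where $y\in\R^2$ and $t$ is the coordinate on $\R$. To first order, minimality reads $\Delta f=-2mf/|x|^3$. The right-hand side has integral $-4\pi m\operatorname{sign}f$ over a plane at constant height. So if $f$ has the sign of $t$, it is the potential of a line whose two halves carry opposite charges, namely $f\approx 2m\arsinh(t/|y|)$. Solving for $t$ gives exponential growth. Thus the level sets of $u$ drift away from the core, like the Plateau solutions in \cite[Corollary 3]{Car16}, and they do so at a logarithmic rate.

The proof has to overcome three difficulties.
\begin{enumerate}
\item The product $M\times\R$ is not asymptotically flat, because its metric does not decay along the $t$-axis, and the graph may follow that axis forever. Hence the structure theorems for ends in \cite{Car16, EK23} do not apply. We use an improvement of flatness in the style of De Giorgi and Savin \cite{Sav07}, together with a maximum principle that holds across the core.
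\item For general asymptotics, the charge distribution has no sign and we have no uniform bound on its total variation per unit length. The mass appears only after a cancellation.
\item Equation \eqref{mse} degenerates exponentially along solutions of vertical type. We prove uniqueness by comparing the functions $f$ instead, and this requires a second cancellation.
\end{enumerate}

\section{Definitions and notations}

Throughout, $3\leq n<8$ and all metrics are smooth.

\begin{definition}
We call $(M^n,g)$ asymptotically flat if its scalar curvature is integrable and the complement of a compact set has coordinates $x$, ranging over the exterior of a ball in $\R^n$, in which $h=g-\delta$ satisfies
\[
|h|+|x||\partial h|+|x|^2|\partial^2h|\leq C|x|^{-\tau_0}\qquad\textrm{for some }\tau_0>\tfrac{n-2}{2}.
\]
When $n=3$, the ADM mass is
\[
m=\frac{1}{16\pi}\lim_{r\to\infty}\int_{|x|=r}(\partial_jh_{ij}-\partial_ih_{jj})\frac{x^i}{|x|}.
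\]
\end{definition}

We fix exponents
\[
\tau\in(1/2,1)\ \textrm{ with }\ \tau\leq\tau_0,\qquad \beta=1-\tau\in(0,1/2).
\]
We extend $x$ to a smooth map $M\to\R^n$ and set $M_r=\{|x|\leq r\}$ and $M_\infty=M$. We fix a large radius $r_0$, so that for $r\geq r_0$ the boundary of $M_r$ is a strictly mean-convex coordinate sphere. We also extend $h$ from $\{|x|\geq r_0\}$ to all of $\R^n$, in such a way that $\delta+h$ is a metric.

\begin{theorem}[\cite{SY79, Wit81, Bar86}]\label{pmt}
If $n=3$ and $R\geq0$, then $m>0$ unless $(M,g)$ is isometric to $\R^3$.
\end{theorem}

A set is called \textsl{minimizing} if it minimizes perimeter under compactly supported changes. The subgraph of a solution of \eqref{mse} is minimizing, by calibration, and $\Omega\times\R$ is minimizing if and only if $\Omega$ is. Any sequence of minimizing sets has a subsequence that converges to a minimizing set, and the boundaries then converge locally in the Hausdorff sense. We shall also use the following classical facts.

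\begin{theorem}\label{facts}\
\begin{enumerate}
\item[(a)] There is $\eta_0>0$ with the following property. Let $E$ be minimizing in the unit ball of $\R^{n+1}$, for a metric that is $\eta$-close to $\delta$ in $\mathcal{C}^2$, where $\eta\leq\eta_0$. Suppose that $\partial E$ contains the origin and lies within distance $\eta$ of a hyperplane. Then $\partial E\cap B_{1/2}$ is cut out by the graph, over that hyperplane, of a function of $\mathcal{C}^{2,1/2}$ norm at most $C\eta$.
\item[(b)] A minimizing set in $\R^{n+1}$, $n<8$, that has non-empty boundary and contains all its downward translates is a half-space.
\item[(c)] On a compact smooth domain with strictly mean-convex boundary, the Dirichlet problem for \eqref{mse} is solvable for all smooth data. Locally uniformly bounded families of solutions are precompact in $\mathcal{C}^\infty_{loc}$.
\end{enumerate}
\end{theorem}

Part (a) is the regularity theorem of De Giorgi and Allard \cite{Sim83}, combined with Schauder estimates. Part (b) is the Euclidean Bernstein theorem \cite[Chapter 17]{Giu84}; the monotonicity is needed only for $n=7$. For (c) see \cite{Spr07} and \cite[Theorem 7.3]{MX13}.

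\begin{definition}
Let $2r_0\leq T\leq\infty$. A hypersurface $\Sigma$ is admissible in $M_T\times\R$ if it is the graph of a solution of \eqref{mse} on $M_T$, or if $T=\infty$ and $\Sigma=\partial\Omega\times\R$ for a minimizing set $\Omega\subset M$ with $\partial\Omega\neq\emptyset$.
\end{definition}

Every admissible hypersurface has the following property:
\begin{equation}\label{star}
\begin{gathered}
\textrm{if $\Sigma$ meets $M_r\times\{t\}$, where $r_0\leq r\leq T$ and $r<\infty$,}\\
\textrm{then $\Sigma$ meets $\partial M_r\times\{t\}$.}
\end{gathered}
\end{equation}
For a graph this follows from the maximum principle, since $\partial M_r$ is connected. For a cylinder, if it failed we could decrease the perimeter of $\Omega$ by adding or removing $M_r$.

\medskip

\textbf{Notations.} We write $X=(x,t):M\times\R\to\R^{n+1}$ and call $\Ax=\{x=0\}\subset\R^{n+1}$ the axis. For $P\in\Ax$, we denote by $B_\rho(P)$ the preimage under $X$ of the Euclidean ball. Where $|x|\geq r_0$, we let $N$ and $A$ be the \textsl{Euclidean} unit normal and second fundamental form of $\Sigma$; for a graph, $N$ points upwards. We set $\la z\ra=(1+|z|^2)^{1/2}$. The constant $C$ may change from line to line. In Subsection \ref{sec:flat} and Appendix \ref{app:A} it does not depend on $\Sigma$.

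\section{Proof of the classification statements}

The first three subsections are common to all dimensions. The mass enters in Subsection \ref{sec:3}, and Theorem \ref{thm:2} is proved in Subsection \ref{sec:7}.

\subsection{Flatness at infinity}\label{sec:flat}

We begin with a maximum principle that is insensitive to the geometry of the core.

\begin{lemma}\label{lem:max}
There is a constant $C_0$ with the following property. Let $\Sigma$ be admissible in $M_T\times\R$, let $\ell$ be an affine function on $\R^{n+1}$ with $|D\ell|\leq2$, and let $a\geq0$, $t_1\in\R$. For finite $\rho_1\in[2r_0,T]$ and $\rho_2>0$, the maximum of
\[
\psi=\ell(X)+a\big(|x|^2-(t-t_1)^2\big)+C_0|x|^\beta
\]
on $\Sigma\cap\{|x|\leq\rho_1,\ |t-t_1|\leq\rho_2\}$ is attained where $|x|=\rho_1$ or $|t-t_1|=\rho_2$.
\end{lemma}

\begin{proof}
For $0<\gamma\leq2$, the Euclidean Hessian of $|x|^\gamma$ on $\R^{n+1}$ has eigenvalues $\gamma|x|^{\gamma-2}(\gamma-1,1,\ldots,1,0)$. Its trace on any hyperplane is therefore at least $\gamma(\gamma+n-3)|x|^{\gamma-2}\geq\gamma^2|x|^{\gamma-2}$. Since $\Sigma$ is minimal and $r_0$ is large, on $\Sigma\cap\{|x|>r_0\}$ we have
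\[
\Delta_\Sigma|x|^\beta\geq\tfrac{\beta^2}{2}|x|^{-1-\tau},\quad \Delta_\Sigma|x|^2\geq3,\quad \Delta_\Sigma(t-t_1)^2\leq2,\quad |\Delta_\Sigma\ell|\leq C|x|^{-1-\tau}.
\]
So $\psi$ is strictly subharmonic there if $C_0$ is large. Given a point of $\Sigma$ with $|x|\leq r_0$, property \eqref{star} provides another one with the same $t$ and with $|x|=2r_0$. The value of $\psi$ at the second point is larger by at least $C_0(2^\beta-1)r_0^\beta-6r_0$, which is positive if $C_0$ is large.
\end{proof}

This allows flatness to be propagated to smaller balls centered on the axis. The proof is given in Appendix \ref{app:A}.

\begin{lemma}\label{lem:decay}
Let $\Sigma$ be admissible in $M_T\times\R$, let $P\in\Ax$ and let $\nu$ be a unit vector. If $\osc_{\Sigma\cap B_S(P)}\nu\cdot X\leq\e S$ for some finite $S\leq T$, then
\[
\osc_{\Sigma\cap B_\rho(P)}\nu\cdot X\leq C(\e\rho+\rho^\beta)\qquad\textrm{for }1\leq\rho\leq S.
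\]
\end{lemma}

We shall use it to obtain bounds of the form
\begin{equation}\label{flat}
\osc_{\Sigma\cap B_\rho(P)}\nu\cdot X\leq C\rho^\beta\qquad\textrm{for all }P\in\Ax\textrm{ and }1\leq\rho\leq T.
\end{equation}
Suppose \eqref{flat} holds, and let $(x,t)\in\Sigma$ with $r_1\leq|x|\leq T/2$, where $r_1$ is a large constant. The ball of radius $|x|/2$ about this point lies in $B_{2|x|}((0,t))$. By Theorem \ref{facts}(a), in the concentric ball of radius $|x|/4$ the hypersurface $\Sigma$ is a single graph over $\nu^\perp$, and for one choice of sign
\begin{equation}\label{gauss}
|N\mp\nu|+|x||A|\leq C|x|^{-\tau}.
\end{equation}

\begin{lemma}\label{lem:gauss}
If $\Sigma$ is admissible in $M\times\R$, then \eqref{flat} holds for some unit vector $\nu$. For the graph of an entire solution $u$ one can take $\nu=\nu(u):=\lim_{x\to\infty}N$, and
\begin{equation}\label{unif}
|N-\nu(u)|\leq C|x|^{-\tau}\qquad\textrm{for }|x|\geq r_1.
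\end{equation}
\end{lemma}

\begin{proof}
Write $\Sigma=\partial E$, where $E$ is the subgraph or the solid cylinder. For a suitable sequence $S_j\to\infty$, the sets $E/S_j$ converge in $\R^{n+1}\setminus\Ax$ to a minimizing set $E_\infty$. A tube of radius $\delta$ around $\Ax$ has locally boundary area $O(\delta^{n-1})$, so $E_\infty$ is minimizing in all of $\R^{n+1}$. By \eqref{star} we have $0\in\partial E_\infty$. Hence $\partial E_\infty$ is a hyperplane $\nu^\perp$, by Theorem \ref{facts}(b).

The rescaled boundaries converge to $\nu^\perp$ locally in $\{|x|\geq\delta\}$, for each $\delta>0$. By \eqref{star}, each of their points with $|x|<\delta$ lies within $2\delta$ of one with $|x|=\delta$. It follows that $\osc_{\Sigma\cap B_{S_j}(P)}\nu\cdot X=o(S_j)$ for every fixed $P\in\Ax$. Lemma \ref{lem:decay} now gives \eqref{flat} as $j\to\infty$. For a graph, $\Sigma\cap\{|x|\geq r_1\}$ is connected, so the sign in \eqref{gauss} is constant.
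\end{proof}

The vector $\nu(u)$ lies in the closed upper hemisphere. If it equals $(-p,1)/\la p\ra$, then $u$ is of linear type with slope $p$. If it equals $(-e,0)$, then $u$ is of vertical type with direction $e$. So every entire solution is of one of the two types. Since \eqref{unif} is uniform in $u$, the map $u\mapsto\nu(u)$ is continuous for $\mathcal{C}^\infty_{loc}$ convergence.

\subsection{Solutions of linear type}

In both of our uniqueness proofs, the blow-down scales are the classical P\'olya peaks.

\begin{lemma}\label{lem:polya}
Let $\mu:[\rho_0,\infty)\to[0,\infty)$ be continuous, and suppose that $\kappa=\limsup_{\rho\to\infty}\log\mu(\rho)/\log\rho$ is finite. There are $\rho_j\to\infty$ such that $\mu(\rho_j)>0$ and
\[
\mu(\lambda\rho_j)\leq\mu(\rho_j)\max\{\lambda^{\kappa-1/4},\lambda^{\kappa+1/4}\}\qquad\textrm{whenever }\lambda\rho_j\geq\rho_0.
\]
\end{lemma}

\begin{proof}
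The function $\rho^{1/4-\kappa}\mu$ is unbounded. So there are $\rho_j'\to\infty$ at which it is positive and at least as large as at all earlier points. The function $\rho^{-1/4-\kappa}\mu$ tends to zero, and we let $\rho_j$ maximize it on $[\rho_j',\infty)$. The second choice gives the inequality for $\lambda\rho_j\geq\rho_j'$, and the first one extends it to the remaining values.
\end{proof}

\begin{lemma}\label{lem:linear}
For every $p\in\R^n$ there is exactly one entire solution of slope $p$.
\end{lemma}

\begin{proof}
Fix $o\in M_{r_0}$ and let $\nu=(-p,1)/\la p\ra$. Let $u_T$ solve \eqref{mse} on $M_T$ with boundary values $p\cdot x$. Lemma \ref{lem:max}, with $a=0$ and $\rho_2$ large, gives $|\nu\cdot X|\leq C_0T^\beta$ on its graph. By Lemma \ref{lem:decay}, the graph satisfies \eqref{flat} and hence \eqref{gauss}. Thus $|Du_T-p|\leq C|x|^{-\tau}$ for $r_2\leq|x|\leq T/2$, with $C$ and $r_2$ independent of $T$. By the maximum principle the functions $u_T-u_T(o)$ are locally uniformly bounded, and a subsequence converges to a solution of slope $p$.

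Let $d$ be the difference of two solutions of slope $p$, with $d(o)=0$, and suppose that $d\not\equiv0$. The function $\mu(\rho)=\max_{|x|=\rho}|d|$ is non-decreasing, and it is $O(\rho^\beta)$ by \eqref{unif}. So Lemma \ref{lem:polya} applies with $\kappa\in[0,\beta]$. Moreover $\partial_i(a_{ij}\partial_jd)=0$ on the end, where $(a_{ij})$ tends to a constant positive definite matrix at infinity. A subsequence of $d(\rho_j\,\cdot)/\mu(\rho_j)$ therefore converges locally uniformly on $\R^n\setminus\{0\}$ to a non-zero solution of an elliptic equation with constant coefficients. The limit is bounded near the origin and is $O(|x|^{3/4})$ at infinity, so it is constant. Hence $d$ has a strict sign on $\partial M_{\rho_j}$ for large $j$. As $d(o)=0$, this contradicts the maximum principle.
\end{proof}

\subsection{Vertical ends}

Let $u$ be of vertical type, with graph $\Sigma$. We rotate the coordinates so that its direction is $e_n$, and write $x=(y,x^n)$ and $Y=(y,t)\in\R^n$. The indices $a,b$ run from $1$ to $n-1$.

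\begin{lemma}\label{lem:graph}
Outside a compact set, $\Sigma$ is the graph $\{x^n=f(Y)\}$ of a smooth function $f:\R^n\to\R$. With $r=1+|y|+|f|$, we have
\begin{gather}
|Df|+r|D^2f|\leq Cr^{-\tau},\label{Df}\\
|f(y,s)-f(0,t)|\leq C\la(y,s-t)\ra^\beta.\label{holder}
\end{gather}
Moreover $\partial_tf>0$ for large $|Y|$, and $H(t):=f(0,t)\to\pm\infty$ as $t\to\pm\infty$.

Similarly, let $\Omega\subset M$ be minimizing, with $\partial\Omega\neq\emptyset$. After a rotation and outside a compact set, $\partial\Omega$ is the graph of a function $f(y)=O(\la y\ra^\beta)$ satisfying \eqref{Df}.
\end{lemma}

\begin{proof}
By \eqref{flat} we have $|x^n|\leq C\la X\ra^\beta$ on $\Sigma$, and so $|x^n|\leq C\la Y\ra^\beta$. In particular the projection $Y:\Sigma\to\R^n$ is proper. The part of $\Sigma$ over any compact subset of $M$ is compact, so $|x|\to\infty$ on $\Sigma$ as $|Y|\to\infty$. By \eqref{gauss}, the projection is then a covering map over the exterior of a large ball. It has only one sheet: for large $|y|$, the whole fiber over $(y,0)$ lies in one of the balls where $\Sigma$ is a single graph. This defines $f$ near infinity. We extend it smoothly, and \eqref{Df} follows from \eqref{gauss}.

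Let $L\geq1$ be a Lipschitz constant of $f$, and let $\rho=\la(y,s-t)\ra$. If $|H(t)|\geq2L\rho$, then $|f|\geq\rho$ on the segment from $(0,t)$ to $(y,s)$, and \eqref{holder} follows from \eqref{Df}. Otherwise the two points of the graph lie within $C\rho$ of the point $(0,t)\in\Ax$. Then \eqref{holder} follows from \eqref{flat}, because the graph of $f$ stays at bounded distance from $X(\Sigma)$.

For large $|Y|$ we have $u(y,f(y,t))=t$ and $\partial_nu>0$, so $\partial_tf>0$. Since $u$ is locally bounded, $|H(t)|\to\infty$, and the signs are as stated.

For $\partial\Omega\times\R$, the vector $\nu$ in \eqref{flat} must be horizontal, and we rotate it to $e_n$. The covering argument then applies to the projection $y:\partial\Omega\to\R^{n-1}$, as $\partial\Omega$ is unbounded by \eqref{star}.
\end{proof}

Let $F(y,z,p)$ be the area integrand for graphs $x^n=z$ of slope $p=(p_a,p_t)$ in the metric $\delta+h+dt^2$. It is a smooth function of $h(y,z)$ and $p$. It is even in $p_t$, and has the Taylor expansion
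\begin{equation}\label{F}
F=1+\sigma+h_{an}p_a+\tfrac12|p|^2+O(|h|^2+|h||p|^2+|p|^4),\qquad\sigma=\tfrac12h_{aa}.
\end{equation}
For large $|Y|$ the function $f$ solves $\dv F_p=F_z$. By \eqref{Df}, on all of $\R^n$ we get
\begin{equation}\label{eq}
\Delta f=\mathcal{H}(y,f)+O(r^{-1-2\tau}),\qquad\mathcal{H}=\partial_n\sigma-\partial_ah_{an}.
\end{equation}
Let $G=c_n|Y|^{2-n}$ be the fundamental solution of $-\Delta$ on $\R^n$. Then
\begin{equation}\label{green}
H(t)-H(0)=-\int\!\!\int\big(G(y,s-t)-G(y,s)\big)\Delta f(y,s)\,dy\,ds.
\end{equation}
Indeed, for fixed $t$ the kernel is $O(|Y|^{1-n})$ at infinity, and $\Delta f=O(\la y\ra^{-1-\tau})$. So the integral converges absolutely. If we insert a cutoff at $|Y|\sim\rho$ and integrate by parts twice, the error is $O(\rho^{\beta-1})$, because $f=O(\la Y\ra^\beta)$.

\subsection{The proof for $n=3$}\label{sec:3}

Let $R_0=\partial_i\partial_jh_{ij}-\Delta\tr h$ be the linearized scalar curvature. On the end, $R_0=R+O(|x|^{-2-2\tau})$. Hence $R_0$ is integrable on $\R^3$, and by the divergence theorem
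\begin{equation}\label{mass}
\int_{\R^3}R_0=16\pi m.
\end{equation}
Collecting the terms of $R_0$ that contain a derivative in $y$, we find
\begin{equation}\label{ident}
\partial_3^2\sigma=-\tfrac12R_0+\partial_aV_a,\qquad V_a=\tfrac12\big(\partial_bh_{ab}+2\partial_3h_{a3}-\partial_a\tr h\big).
\end{equation}
The fields $V_a$ and $\partial_3h_{a3}$ are $O(|x|^{-1-\tau})$, so their divergences integrate to zero over horizontal planes. Therefore
\begin{equation}\label{slab}
\int_{\R^2}\big[\mathcal{H}(y,z)\big]_{z=z_1}^{z=z_2}\,dy=\int_{\R^2}\big[\partial_3\sigma(y,z)\big]_{z=z_1}^{z=z_2}\,dy=-\frac12\int_{z_1}^{z_2}\!\!\int_{\R^2}R_0\,dy\,dz.
\end{equation}

\begin{lemma}\label{lem:rate}
For a solution of vertical type, $H(t)=(2m+o(1))\arsinh t$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
For each $y\neq0$, the kernel in \eqref{green} has zero integral in $s$. So we may replace $\Delta f$ in \eqref{green} by
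\[
\omega(y,s)=\Delta f(y,s)-\mathcal{H}(y,0).
\]
We have $|\mathcal{H}|+\la y\ra|\partial_3\mathcal{H}|\leq C\la y\ra^{-1-\tau}$. Together with \eqref{holder} and \eqref{eq}, this gives, for all $y$, $s$ and $t$,
\begin{align}
|\Delta f(y,s)-\mathcal{H}(y,H(t))|&\leq C\la y\ra^{-2-\tau}\la(y,s-t)\ra^\beta,\label{q1}\\
|\mathcal{H}(y,H(t))-\mathcal{H}(y,0)|&\leq C|H(t)|^{1/2}\la y\ra^{-3/2-\tau}.\label{q2}
\end{align}

We first compute the charge $Q(s)=\int_{\R^2}\omega(y,s)\,dy$. For $t=s$, the right-hand side of \eqref{q1} is the integrable function $C\la y\ra^{-1-2\tau}$. The left-hand side tends to zero for each fixed $y$ as $|s|\to\infty$, because $|f(y,s)|\to\infty$. By dominated convergence and \eqref{slab},
\[
Q(s)=-\frac12\int_0^{H(s)}\!\!\int_{\R^2}R_0\,dy\,dz+o(1).
\]
Hence $Q$ is bounded and has limits $Q_\pm$ at $\pm\infty$. By \eqref{mass},
\[
Q_+-Q_-=-8\pi m.
\]

Next we replace $4\pi G(y,s)$ by $k(s)=\la s\ra^{-1}$. For fixed $y$, the difference of these two functions has a constant sign, and its integral in $s$ is $-2\log|y|$. It is also $O(\la y\ra^2|s|^{-3})$ for $|s|\geq2\la y\ra$. So for $\gamma\in\{0,\beta\}$
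\[
\int_\R|4\pi G(y,s)-k(s)|\,\la(y,s)\ra^\gamma\,ds\leq C\la y\ra^\gamma\big(1+\big|\log|y|\big|\big).
\]
Both $2+\tau-\beta$ and $3/2+\tau$ are greater than $2$. Thus \eqref{q1} and \eqref{q2} imply
\[
\int\!\!\int|4\pi G(y,s-t)-k(s-t)|\,|\omega(y,s)|\,dy\,ds\leq C\big(1+|H(t)|^{1/2}\big).
\]
We use this at $t$ and at $0$. Since $|H(t)|\to\infty$, formula \eqref{green} becomes
\[
(1+o(1))H(t)=-\frac{1}{4\pi}\int_\R\big(k(s-t)-k(s)\big)Q(s)\,ds.
\]
The function $k(s-t)-k(s)$ is bounded by $1$ and has $L^1$ norm $O(\log|t|)$. Its integral over $\{\pm s>0\}$ is $\pm\arsinh t$. The right-hand side therefore equals
\[
-\frac{Q_+-Q_-}{4\pi}\arsinh t+o(\log|t|)=(2m+o(1))\arsinh t. \qedhere
\]
\end{proof}

The solutions of vertical type will be obtained as limits of solutions with diverging slopes. In $\R^3$ such graphs converge to vertical hyperplanes, and the next lemma excludes this. When $R\geq0$, its first assertion is the theorem of Chodosh and Eichmair quoted in the Introduction. As we impose no sign on $R$, we include a proof. It uses vertical translations and the logarithmic cutoff, in the spirit of \cite{SY79}. The deduction of the second assertion follows Miranda's theory of generalized solutions \cite[Chapter 16]{Giu84}.

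\begin{lemma}\label{lem:compact}
If $m>0$, then $M$ contains no minimizing set with non-empty boundary. Consequently, the entire solutions that vanish at a given point $o$ form a compact subset of $\mathcal{C}^\infty_{loc}(M)$.
\end{lemma}

\begin{proof}
Suppose that $\Omega$ is such a set. By Lemma \ref{lem:graph}, its boundary consists of a compact piece and the graph of $f$ over $\{|y|\geq\rho_0\}$, for some $\rho_0>r_0$. For $\rho>\rho_0$, let $\eta(y)$ equal $1$ for $|y|\leq\rho$, vanish for $|y|\geq\rho^2$, and be affine in $\log|y|$ in between. For large $L$, the graphs of $f\pm L\eta$ over $\R^2$ avoid $\{|x|\leq r_0\}$, and they bound competitors for $\Omega$ in $M$. Writing $F[\phi]=F(y,\phi,D\phi)$, we obtain
\[
\int_{\R^2}\big(F[f+L\eta]+F[f-L\eta]-2F[f]\big)\,dy\geq-2\int_{|y|\leq\rho_0}F[f]\,dy.
\]
On the annulus $\rho\leq|y|\leq\rho^2$ the integrand is $O(|y|^{-2-\tau}+|D\eta|^2)$, for fixed $L$. Letting $\rho\to\infty$, we see that
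\[
\Phi(L)=\int_{\R^2}\big(F[f+L]+F[f-L]-2F[f]\big)\,dy
\]
is bounded from below as $L\to\infty$. On the other hand, \eqref{F} and the bounds on $f$ give
\[
F_z[f\pm L]=\partial_3\sigma(y,\pm L)+O\big((|y|+L)^{-1-\tau}\la y\ra^{-\tau}\big).
\]
The error has integral $O(L^{1-2\tau})$. So $\Phi'(L)\to-8\pi m<0$, by \eqref{slab} and \eqref{mass}. This is a contradiction.

For the second assertion, by Theorem \ref{facts}(c) it suffices to prove local uniform bounds. If these fail then, after changing signs, there are entire solutions with $u_j(o)=0$ and $\max_{M_r}u_j\to\infty$, for some $r\geq r_0$ with $o\in M_r$. A subsequence of the subgraphs converges to a minimizing set $E$ whose boundary meets $M_r\times\{t\}$ for every $t\geq0$. The downward translates of $E$ decrease to a minimizing cylinder $\Omega\times\R$ whose boundary meets $M_r\times\{0\}$. This contradicts the first assertion.
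\end{proof}

We turn to uniqueness. Assume that $m>0$ and that $R=O(|x|^{-q})$ with $q>3$. Taking $\tau$ closer to $1/2$, we may suppose that
\begin{equation}\label{R0}
R_0=O(\la x\ra^{-2-2\tau}).
\end{equation}
Let $u$ and $\tilde u$ be two solutions with direction $e_3$. Let $f$ and $\tilde f$ be the functions given by Lemma \ref{lem:graph}, and put $d=f-\tilde f$. The following lemma is proved in Appendix \ref{app:B}. Its point is that the convergence is uniform across the line $\{y=0\}$.

\begin{lemma}\label{lem:blow}
Let $\rho_j\to\infty$ and $\mu_j>0$. If the functions $d(\rho_j\,\cdot)/\mu_j$ are locally uniformly bounded on $\R^3\setminus\{0\}$, then a subsequence converges locally uniformly on $\R^3\setminus\{0\}$ to a harmonic function.
\end{lemma}

\begin{lemma}\label{lem:unique}
The function $u-\tilde u$ is constant.
\end{lemma}

\begin{proof}
We claim that if $u-\tilde u$ changes sign, then $d=O(|Y|^{-5/4})$.

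Let $|x|$ be large, and set $t=u(x)$ and $\tilde t=\tilde u(x)$, so that $x^3=f(y,t)=\tilde f(y,\tilde t)$. Outside a fixed ball we have $\partial_t\tilde f>0$, and on that ball $\tilde f$ is bounded. Since $|y|$ or $|x^3|$ is large, it follows that $d(y,t)=\tilde f(y,\tilde t)-\tilde f(y,t)$ has the sign of $\tilde t-t$. By the maximum principle, all components of $\{u>\tilde u\}$ and of $\{u<\tilde u\}$ are unbounded. The graph of $u$ over such a component is connected, so it meets $\{|Y|=\rho\}$ for all large $\rho$. Hence, if $u-\tilde u$ changes sign, then $d$ changes sign on every large sphere.

Let $\mu(\rho)=\max_{|Y|=\rho}|d|$, which is $O(\rho^\beta)$. If $\mu$ is not $O(\rho^{-5/4})$, then Lemma \ref{lem:polya} applies with $\kappa\in[-5/4,\beta]$. By Lemma \ref{lem:blow}, a subsequence of $d(\rho_j\,\cdot)/\mu(\rho_j)$ converges to a harmonic function on $\R^3\setminus\{0\}$. This function is $O(|Y|^{-3/2})$ at the origin and $O(|Y|^{3/4})$ at infinity, so it has the form $c_1+c_2/|Y|$. It is thus equal to $1$ or to $-1$ on the whole unit sphere. Then $d$ has a strict sign on $\{|Y|=\rho_j\}$ for large $j$, which is a contradiction. The claim is proved.

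If $u-\tilde u$ is not constant, then $u-(\tilde u+c)$ changes sign for two values $c=c'$ and $c=c''$. The graph of $\tilde u+c$ is described by $\tilde f(y,t-c)$. Applying the claim twice, we get
\[
\tilde f(0,t-c')-\tilde f(0,t-c'')=O(t^{-5/4})\qquad\textrm{as }t\to\infty.
\]
Summing over an arithmetic progression of step $|c'-c''|$ contradicts the fact that $\tilde f(0,t)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Lemma \ref{lem:gauss} gives the dichotomy, and Lemma \ref{lem:linear} classifies the solutions of linear type. For a solution of vertical type we have $H(t)\to+\infty$ as $t\to+\infty$, so Lemma \ref{lem:rate} forces $m\geq0$.

Now let $m>0$. By Lemma \ref{lem:compact}, the continuous map $u\mapsto\nu(u)$ has compact image. This image contains the open upper hemisphere, and hence also the equator. This proves (1).

For (2), we may assume that $e=e_3$. For large $|x|$, \eqref{holder} gives
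\[
x^3=f(y,u(x))=H(u(x))+O(|x|^\beta).
\]
By Lemma \ref{lem:rate}, for every $\e>0$ there is $C_\e$ such that $|2m\arsinh t-H(t)|\leq\e|H(t)|+C_\e$ for all $t\in\R$. These two facts imply \eqref{rate}.

Under the hypothesis of (3), Lemmas \ref{lem:linear} and \ref{lem:unique} show that $\nu$ is injective on solutions modulo constants. It is then a continuous bijection from a compact space onto the closed hemisphere, hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
If $(M,g)$ is not isometric to $\R^3$, then $m>0$ by Theorem \ref{pmt}. The upper limit in the statement is zero for solutions of linear type. Solutions of vertical type exist, and for them it equals $1/(2m)$ by \eqref{rate}.
\end{proof}

\subsection{The proof for $4\leq n<8$}\label{sec:7}

In these dimensions a charged line has finite potential, so the level sets cannot drift away.

\begin{proof}[Proof of Theorem \ref{thm:2}]
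By Lemmas \ref{lem:gauss} and \ref{lem:linear}, we only need to exclude solutions of vertical type. Suppose that there is one. We now have $\tau_0>1$ and $\mathcal{H}=O(|x|^{-1-\tau_0})$. So \eqref{eq} gives $|\Delta f|\leq C\la y\ra^{-2-\e}$ for some $\e>0$. Since $\int_\R G(y,s)\,ds=C|y|^{3-n}$, formula \eqref{green} yields
\[
|H(t)-H(0)|\leq C\int_{\R^{n-1}}|y|^{3-n}\la y\ra^{-2-\e}\,dy<\infty,
\]
uniformly in $t$. This contradicts Lemma \ref{lem:graph}.
\end{proof}

\appendix

\section{Improvement of flatness along the axis}\label{app:A}

Lemma \ref{lem:decay} follows by iterating the next statement. The oscillation over the empty set is understood to be zero.

\begin{lemma}\label{lem:step}
There are constants $\theta\in(0,1/8)$, $\e_0>0$ and $C_1$ with the following property. Let $\Sigma$ be admissible in $M_T\times\R$, let $P\in\Ax$ and $\rho\leq T$, and let $\nu$ be a unit vector such that
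\[
\osc_{\Sigma\cap B_\rho(P)}\nu\cdot X\leq\e\rho,\qquad\textrm{where }\ C_1\rho^{-\tau}\leq\e\leq\e_0.
\]
Then there is a unit vector $\nu'$ with $|\nu'-\nu|\leq C_1\e$ and $\osc_{\Sigma\cap B_{\theta\rho}(P)}\nu'\cdot X\leq\frac12\e\theta\rho$.
\end{lemma}

\begin{proof}
The number $\theta$ will be chosen at the end, depending only on $n$. Suppose that the statement fails along a sequence with $\e_j\to0$ and $\rho_j^{-\tau}=o(\e_j)$. We translate in $t$ and rescale, so that the balls become $B_1$. On compact sets disjoint from $\Ax$, the rescaled metrics equal $\delta+o(\e_j)$ in $\mathcal{C}^2$. Each $\Sigma_j$ has a point in $B_\theta$, and we let $c_j$ be the value of $\nu_j\cdot X$ there. Then $|\nu_j\cdot X-c_j|\leq\e_j$ on $\Sigma_j\cap B_1$. Passing to a subsequence, the hyperplanes $\Pi_j=\{\nu_j\cdot X=c_j\}$ converge to a hyperplane $\Pi$ at distance at most $\theta$ from the origin, and the $\Sigma_j$ have a Hausdorff limit in $B_1\setminus\Ax$.

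This limit is a relatively closed subset of $\Pi\cap B_1\setminus\Ax$. It is non-empty by \eqref{star}, and relatively open by Theorem \ref{facts}(a). Since $n\geq3$, the set $\Pi\cap B_1\setminus\Ax$ is connected, so the limit is all of it. By Theorem \ref{facts}(a) again, on compact subsets of $B_1\setminus\Ax$ the hypersurface $\Sigma_j$ is the graph of a function $\e_jw_j$ over $\Pi_j$. A subsequence of $w_j$ converges in $\mathcal{C}^2_{loc}$ to a harmonic function $w$ with $|w|\leq1$. A line has zero capacity in dimension $n\geq3$, so $w$ extends harmonically to $\Pi\cap B_1$.

Let $w^\ast$ be the first order Taylor polynomial of $w$ at the center of $\Pi\cap B_1$, extended to $\R^{n+1}$ so as to be constant in the normal direction. Set $\ell_j=\nu_j\cdot X-c_j-\e_jw^\ast$. For a dimensional constant $C_2$ and for large $j$, we have $|D\ell_j-\nu_j|\leq C_2\e_j$ and
\[
|\ell_j|\leq C_2\e_j\ \textrm{ on }\Sigma_j\cap B_1,\qquad|\ell_j|\leq C_2\theta^2\e_j\ \textrm{ on }\Sigma_j\cap B_{3\theta}\cap\{|x|\geq\theta^2\}.
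\]

It remains to extend the second bound to the region near the axis. Given $|t_1|\leq\theta$, we apply Lemma \ref{lem:max} to $\pm\ell_j$ on $\{|x|\leq\theta^2,\ |t-t_1|\leq\theta\}$, with $a=C_2\e_j/\theta^2$. In the rescaled variables, the last term of $\psi$ is $C_0\rho_j^{-\tau}|x|^\beta=o(\e_j)$. On both parts of the boundary we have $\psi\leq2C_2\theta^2\e_j+o(\e_j)$, while $\psi\geq\pm\ell_j$ where $t=t_1$. Hence $|\ell_j|\leq3C_2\theta^2\e_j$ on all of $\Sigma_j\cap B_\theta$. If $\theta$ is small in terms of $C_2$, then $\nu'=D\ell_j/|D\ell_j|$ has the required properties for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
The oscillation on $B_\rho(P)$ never exceeds $2\rho$. So we may assume that $\e\leq\e_0$ and $C_1\rho^{-\tau}\leq\e_0$. Let $S_k=\theta^kS$ and $\delta_k=\max\{2^{-k}\e,\,C_1S_k^{-\tau}\}$, and note that $\delta_k/2\leq\delta_{k+1}$. As long as $S_k\geq\rho$, Lemma \ref{lem:step} inductively produces unit vectors $\nu_k$, starting from $\nu_0=\nu$, such that
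\[
\osc_{\Sigma\cap B_{S_k}(P)}\nu_k\cdot X\leq\delta_kS_k,\qquad|\nu_k-\nu|\leq C_1\sum_{i<k}\delta_i\leq C(\e+S_k^{-\tau}).
\]
We conclude by taking the index $k$ for which $S_{k+1}<\rho\leq S_k$.
\end{proof}

\section{The difference of two vertical ends}\label{app:B}

We prove Lemma \ref{lem:blow}. Recall that $n=3$, $m>0$ and \eqref{R0} holds.

\subsection{The linear equation}

For $\lambda\in[0,1]$ let $f_\lambda=\tilde f+\lambda d$. By Lemma \ref{lem:rate} and \eqref{holder},
\[
f_\lambda(y,t)=(2m+o(1))\arsinh t+O(\la y\ra^\beta).
\]
So, for large $|Y|$, the quantity $|y|+|f_\lambda|$ is bounded below by a fixed multiple of
\[
\hat r=|y|+\log|Y|.
\]
By \eqref{Df}, we also have $|Df_\lambda|+\hat r|D^2f_\lambda|\leq C\hat r^{-\tau}$. Let $\mathbf{a}$, $\mathbf{b}$ and $\mathbf{c}$ be the averages over $\lambda$ of $F_{pp}$, $F_{pz}$ and $F_{zz}$, evaluated at $(y,f_\lambda,Df_\lambda)$. Subtracting the equations for $f$ and $\tilde f$ gives $\dv(\mathbf{a}Dd+\mathbf{b}d)=\mathbf{b}\cdot Dd+\mathbf{c}d$. Thus, for large $|Y|$,
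\begin{equation}\label{lin}
\dv(\mathbf{a}Dd)=Wd,\qquad W=\mathbf{c}-\dv\mathbf{b},
\end{equation}
and the coefficients satisfy
\begin{equation}\label{coef}
|\mathbf{a}-I|+\hat r|D\mathbf{a}|+\hat r|\mathbf{b}|+\hat r^2|W|\leq C\hat r^{-\tau}.
\end{equation}

We claim that for large $|t|$ there is the further cancellation
\begin{equation}\label{cancel}
\Big|\int_{\R^2}W(y,t)\,dy\Big|\leq C(\log|t|)^{-2\tau}.
\end{equation}
The term $\partial_a\mathbf{b}_a$ integrates to zero. The integrand $F$ does not depend on $t$, so
\[
\partial_t\big(F_{p_tz}(y,f_\lambda,Df_\lambda)\big)=F_{p_tzz}\,\partial_tf_\lambda+F_{p_tzp}\cdot D\partial_tf_\lambda=O(\hat r^{-2-2\tau}).
\]
Finally, by \eqref{F}, \eqref{ident}, \eqref{R0} and the chain rule,
\[
F_{zz}(y,f_\lambda,Df_\lambda)=\partial_3^2\sigma(y,f_\lambda)+O(\hat r^{-2-2\tau})=\partial_a\big(V_a(y,f_\lambda)\big)+O(\hat r^{-2-2\tau}).
\]
Integrating in $y$ proves \eqref{cancel}.

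\subsection{Convergence across the axis}

Away from $\{y=0\}$, the rescaled equations \eqref{lin} converge to the Laplace equation, by \eqref{coef}. There the assertion of Lemma \ref{lem:blow} follows from interior estimates. So we fix $t_0\neq0$ and work near $(0,t_0)$, in the original variables. We write $\rho=\rho_j$ and $\Lambda=\log\rho$, and replace $d$ by $d/\mu_j$. Consider the cylinders
\[
Z_k=\big\{|y|<2^{-k}|t_0|\rho,\ |t-\rho t_0|<2^{-k}|t_0|\rho\big\},\qquad k=1,2,3.
\]
On $Z_1$ we have $|d|\leq C$, and $\hat r$ is comparable to $|y|+\Lambda$. Interior estimates at scale $\hat r$ give $|Dd|\leq C/\hat r$ on $Z_2$. It suffices to show that on $Z_3$ the function $d$ differs from a harmonic function by $o(1)$, uniformly.

For $k=2,3$ we decompose $d=d_0+d_1+d_2$ on $Z_k$, where
\[
d_1=-\dv\Big(G\ast\big(\mathbf{1}_{Z_k}(I-\mathbf{a})Dd\big)\Big),\qquad d_2=-G\ast\big(\mathbf{1}_{Z_k}Wd\big).
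\]
By \eqref{lin}, $d_0$ is harmonic on $Z_k$. Since $\int_\R|DG(y,s)|\,ds\leq C/|y|$, we have
\[
|d_1(y,t)|\leq C\int_{\R^2}\frac{(|y'|+\Lambda)^{-1-\tau}}{|y-y'|}\,dy'\leq C\Lambda^{-\tau}.
\]
In $d_2$ we replace the kernel $G(y-y',s)$ by
\[
G_y(s)=\frac{1}{4\pi}\big((|y|+\Lambda)^2+s^2\big)^{-1/2},
\]
which does not depend on $y'$. After integrating in $s$, the resulting error is at most
\[
C\int_{\R^2}(|y'|+\Lambda)^{-2-\tau}\,\Big|\log\frac{|y-y'|}{|y|+\Lambda}\Big|\,dy'\leq C\Lambda^{-\tau}.
\]
To check the last inequality, scale to $\Lambda=1$; for $|y|\geq1$, treat the region $|y|/2\leq|y'|\leq2|y|$ separately. We have shown that
\begin{equation}\label{d2}
d_2(y,t)=-\int G_y(t-s)J_k(s)\,ds+O(\Lambda^{-\tau}),\qquad J_k(s)=\int_{\R^2}(\mathbf{1}_{Z_k}Wd)(y',s)\,dy'.
\end{equation}
The integral of $G_y$ over an interval of length $C\rho$ is at most $C\Lambda$. Moreover $\int_\R|G_y-G_0|\,ds=\frac{1}{2\pi}\log(1+|y|/\Lambda)$.

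First take $k=2$. By \eqref{coef} we have $|J_2|\leq C\Lambda^{-\tau}$. Hence $|d_0|\leq C\Lambda$ on $Z_2$, and so $|Dd_0|\leq C\Lambda/\rho$ on $Z_3$. Combining this with \eqref{d2} and the bound on $d_1$, we get
\[
|d(y,t)-d(0,t)|\leq C\Lambda^{-\tau}\log(2+|y|/\Lambda)+C\Lambda|y|/\rho\qquad\textrm{on }Z_3.
\]

Now take $k=3$, and split $d(y',s)$ in $J_3$ as $d(0,s)+\big(d(y',s)-d(0,s)\big)$. We estimate the first part by \eqref{cancel}; the region outside the cylinder costs $O(\rho^{-\tau})$. We estimate the second part by the last inequality. This gives
\[
|J_3|\leq C\big(\Lambda^{-2\tau}+\Lambda\rho^{-\tau}\big)\leq C\Lambda^{-2\tau}.
\]
By \eqref{d2}, we conclude that $|d-d_0|\leq C(\Lambda^{1-2\tau}+\Lambda^{-\tau})$ on $Z_3$. This tends to zero because $\tau>1/2$, and Lemma \ref{lem:blow} is proved. \qed

\end{document}
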